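\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{fac}[theo]{Fact}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{propo}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{ttt}[theo]{}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{rems}[theo]{Remarks}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbf P}
\newcommand{\bA}{\mathbf A}
\newcommand{\calO}{\mathscr O}
\newcommand{\calT}{\mathscr T}
\newcommand{\calZ}{\mathscr Z}
\newcommand{\calG}{\mathscr G}
\newcommand{\tg}{\rightsquigarrow}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\smallskip\noindent{\em #1}}
\renewcommand{\proofname}{\textup{\textbf{Proof}}}

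\begin{document}

\title{Weak approximation and universal torsors for cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a smooth cubic surface with a rational point, the Galois action on the 27 lines being arbitrary. Over a number field, we show that weak approximation on $S$ is governed by zero-cycles, up to a bounded number of tangent constructions. In particular, a tuple of local inflection points is a limit of rational points if and only if its Chow classes modulo $3$ come from a global zero-cycle. Places of bad reduction are allowed, as are cubics of higher dimension. Over any field of characteristic zero, we show that a universal torsor over $S$ with a rational point is universally $\CH_0$-trivial.
\end{abstract}

\maketitle

\section{Introduction}

\begin{ttt}
The Galois group of the 27 lines on a smooth cubic surface $S$ is a subgroup of $W(E_6)$. Elsenhans and Jahnel \cite{EJ} used the discriminant to detect when it lies in the simple subgroup of order $25\,920$, and found infinitely many surfaces for which it equals that subgroup.

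These groups matter because they are expected to control the rational points. Colliot-Th\'el\`ene and Sansuc conjectured that, over a number field $k$, the set $S(k)$ is dense in the Brauer--Manin set. They made a parallel conjecture for zero-cycles and asked whether a universal torsor with a rational point is rational \cite{CS2,CS3}. When one of the lines is defined over $k$, the surface has a conic bundle structure and much is known. For the two largest groups, no such structure exists.

This article contains two theorems that need no assumption on the Galois group.
\end{ttt}

\begin{ttt}
Let $X$ be a cubic hypersurface over a field $K$. For $p,q\in X(K)$, write $p\tg q$ if there is a $K$-line, not contained in $X$, that cuts out the cycle $2p+q$. On a plane cubic, this is multiplication by $-2$. We call $p$ an {\em inflection point} if $p\tg p$.

For a finite set $\Sigma$ of places of a number field $k$, put $k_\Sigma:=\prod_{v\in\Sigma}k_v$. On $X(k_\Sigma)$, both notions are meant componentwise.
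\end{ttt}

\begin{theo}\label{A}
Let $X$ be a smooth cubic hypersurface of dimension at least two over a number field $k$, with $X(k)\neq\emptyset$. Let $\Sigma$ be a finite set of places and $C$ the closure of $X(k)$ in $X(k_\Sigma)$. Denote by $Y$ the set of all $(y_v)\in X(k_\Sigma)$ for which there is a class $z\in\CH_0(X)$ such that
$$y_v\equiv z \pmod{3\CH_0(X_{k_v})}\qquad\text{for every }v\in\Sigma .$$

\noindent{\rm a)} The set $C$ is open and contained in $Y$.

\noindent{\rm b)} There is an integer $m$ such that every chain $y_0\tg y_1\tg\dots\tg y_m$ in $X(k_\Sigma)$ with $y_0\in Y$ has $y_m\in C$.

\noindent{\rm c)} In particular, an inflection point lies in $C$ if and only if it lies in $Y$.
\end{theo}

\begin{ttt}
On a cubic surface, $Y$ is described by finitely many local Brauer classes. For instance, an inflection point can be approximated as soon as some rational point is Brauer equivalent to it at the finite places in $\Sigma$. Further, the conjecture on zero-cycles implies the conjecture on rational points, as far as inflection points are concerned. See Corollary \ref{surf}.
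\end{ttt}

\begin{theo}\label{B}
Let $S$ be a smooth cubic surface over a field $k$ of characteristic zero and $\calT\to S$ a universal torsor with $\calT(k)\ne\emptyset$. Let $\calT^c$ be a smooth projective model of $\calT$. Then $\deg\colon\CH_0(\calT^c_K)\to\mathbb Z$ is an isomorphism for every field $K\supseteq k$.
\end{theo}

\begin{rems}
i) Swinnerton-Dyer \cite{SD2} proved weak approximation for cubic surfaces with a rational point away from a finite set of places. Theorem \ref{A} is concerned with the places that remain. Salberger and Skorobogatov \cite{SS} passed from zero-cycles to rational points on quartic del Pezzo surfaces, which covers cubic surfaces with a rational line. For cubics of dimension at least ten over totally imaginary fields, see \cite{TiZ}.

ii) Tschinkel and Zhang \cite{TZ} showed that universal torsors with a rational point over quartic del Pezzo surfaces are rational. In degrees one and two, they need not be retract rational \cite{UT}. Theorem \ref{B} treats the degree in between. It implies that all unramified cohomology of $\calT^c$ comes from the base field. The third cohomology group was studied by Cao \cite{Ca}. At the primes different from $3$, Theorem \ref{B} follows from \cite{TZ}. Our contribution is the prime $3$.

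iii) The theorems fall short of the full conjectures. We prove neither the conjecture on zero-cycles nor the rationality of $\calT$. Nor does Theorem \ref{A} treat the $2$-primary part of weak approximation. For example, if $S(\mathbb R)$ has two components, then no tangent construction ends on the oval.
\end{rems}

\begin{ttt}
Both proofs rest on one construction, given in Section \ref{curves}. A point of degree $n$ and a rational point determine, by linear algebra, a rational curve of degree $n$ that is tangent to $X$ at the former and passes through the latter. The residual intersection has degree $n-1$. When the curve is close to a tree of lines, one can follow each of the $n$ points individually.
\end{ttt}

\section{Chords, tangents, and pencils}

\begin{ttt}
Throughout, $k$ has characteristic zero and $X\subset\bP(V)$ is a smooth cubic hypersurface of dimension $r\ge2$ with $X(k)\ne\emptyset$. It is given by a form $f$. We use the same letter for a point and for a vector representing it. For $p\in X$, write
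$$f(p+\tau w)=\tau L_p(w)+\tau^2Q_p(w)+\tau^3f(w)$$
and $T_p:=\ker L_p$. The third point on the chord through $p$ and $q$ is $p\circ q$. Rational equivalence is denoted by $\sim$, the class of a line section by $H$, and the degree zero part of $\CH_0$ by $A_0$.
\end{ttt}

\begin{ttt}\label{sweep}
By \cite{Ko}, there is a dominant rational map $\psi\colon\bA^N\dashrightarrow X$ over $k$. Let $p\in X(K)$ for a field $K\supseteq k$. A general line through $p$ meets $X$ transversally. Hence, for general $\xi\in\bA^N(K)$, the rational map
\begin{equation}\label{eqsweep}
\xi'\longmapsto\psi(\xi')\circ\big(\psi(\xi)\circ p\big)
\end{equation}
sends $\xi$ to $p$ and is submersive there. Its values at $K$-points are $R$-equivalent to $p$. Thus every $R$-equivalence class is Zariski dense. If $K$ is a local field, then $X(K)\to\CH_0(X_K)$ is locally constant.
\end{ttt}

\begin{fac}\label{six}
One has $6A_0(X_K)=0$ for every field $K\supseteq k$.
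\end{fac}

\begin{proof}
Zero-cycles can be moved into any dense open set, so consider a general closed point $p$. In $\bP(T_p/p)=\bP^{r-1}$, the lines of $X$ through $p$ form a set of dimension at most $r-3$. A general line in $\bP^{r-1}$ misses this set and contains a zero of $Q_p$ of degree at most two over $K(p)$. This zero is a line cutting out $3p$. Consequently, $6p\sim2\deg(p)H$.
\end{proof}

\begin{defi}
A {\em configuration} over $K$ is a finite \'etale $K$-scheme together with a morphism to $X$. Equivalently, it is a point $P\in X(E)$ with values in an \'etale $K$-algebra. It is {\em split} if $E=K^n$. Let $\calZ_K$ be the free abelian group on the isomorphism classes of connected configurations. Push-forward gives a map $\calZ_K\to\CH_0(X_K)$.

A {\em pencil} consists of a smooth projective $K$-curve $\Gamma$, possibly disconnected, a morphism $\Gamma\to X$, and a finite morphism $\varphi\colon\Gamma\to\bP^1$ that is \'etale over $0$ and $\infty$. Its {\em boundary} is $\varphi^{-1}(0)-\varphi^{-1}(\infty)\in\calZ_K$. The pencil is {\em constant} if $\Gamma\to X$ has finite image.
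\end{defi}

\begin{lem}\label{pencil}
{\rm a)} An element of $\calZ_K$ whose underlying zero-cycle vanishes is the boundary of a constant pencil.

\noindent{\rm b)} Every non-zero rational function on a smooth connected projective curve is a product of non-constant functions having only simple zeroes and poles.

\noindent{\rm c)} Every element of the kernel of $\calZ_K\to\CH_0(X_K)$ is the boundary of a pencil.
\end{lem}

\begin{proof}
Boundaries form a group, as one may take disjoint unions and invert $\varphi$.

a) Let $\Spec K'\to X$ have image $p$, and write $K'=K(p)[t]/(g)$ with $\deg g=d$. Take $\Gamma=\bP^1_{K(p)}$ and $\varphi=g/\prod_{j=1}^d(t-c_j)$ for general $c_j\in K$. The boundary is $\Spec K'-d\cdot p$. These elements generate the kernel in question.

b) A constant is a quotient of two functions of the required kind. For a non-constant function, write its divisor as $\sum_{j=1}^s\varepsilon_jP_j$ with $\varepsilon_j=\pm1$. Let $A$ be a divisor of large degree. For $0\le j<s$, choose reduced divisors $R_j\in|A+\varepsilon_1P_1+\dots+\varepsilon_jP_j|$ that are pairwise disjoint and miss all the $P_i$. Put $R_s:=R_0$. The divisors $R_{j-1}+\varepsilon_jP_j-R_j$ are principal, have multiplicities $\pm1$, and add up to the given one.

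c) Apply b) to the normalizations of the curves occurring in a rational equivalence. Then apply a).
\end{proof}

\section{Rational curves tangent to the cubic}\label{curves}

\begin{ttt}\label{constr}
{\bf The construction.} Let $n\ge2$. Take points $p_1,\dots,p_n,y\in X$ and distinct scalars $a_1,\dots,a_n$. Write $L_i:=L_{p_i}$ and $Q_i:=Q_{p_i}$. Consider
$$\gamma(t):=y+\sum_{i=1}^n\frac{\rho_i\,p_i}{t-a_i}\,,\qquad\rho_i\neq0 .$$
This curve is tangent to $X$ at $t=a_i$ if and only if
\begin{equation}\label{lin}
L_i(y)+\sum_{j\ne i}\frac{L_i(p_j)}{a_i-a_j}\,\rho_j=0 .
\end{equation}
Let $M$ be the matrix of this linear system. Its diagonal is zero. If \eqref{lin} holds for every $i$, then $f(\gamma(t))=R(t)/\prod(t-a_i)$ for a polynomial $R$ of degree at most $n-1$.

Call $(p,a,y)$ {\em regular} if $\det M\neq0$, the solution has all $\rho_i\ne0$, and $R$ has $n-1$ distinct roots, different from the $a_i$. This is a Zariski open condition. The curve $\gamma$ then defines a configuration
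$$\Theta(p,a,y)\colon\Spec K[t]/(R)\longrightarrow X .$$
The construction is invariant under permutations of the indices. It therefore applies to a point $P\in X(E)$ over an \'etale $K$-algebra of degree $n$, a generator $a\in E$, and a point $y\in X(K)$. The result is defined over $K$. As $\gamma$ has degree $n$,
\begin{equation}\label{class}
2P+y+\Theta(P,a,y)\sim nH .
\end{equation}
\end{ttt}

\begin{ttt}
{\bf Combs.} A {\em comb} consists of points $p_1,\dots,p_n\in X$ and a tangent line $\Lambda=\langle p_1,w\rangle$ at $p_1$. Combs form an irreducible variety. For $i\ge2$, put
$$\alpha_i:=-L_i(w)/L_i(p_1),\qquad w_i:=\alpha_ip_1+w .$$
Thus $w_i$ is the point where $\Lambda$ meets $T_{p_i}$. Let $q_1$ be the residual point of $\Lambda$ and, for $i\geq2$, let $q_i$ be that of the tangent line $\langle p_i,w_i\rangle$. Then $p_i\tg q_i$ for all $i$.

Let $M^0$ be the $n\times n$-matrix with zero diagonal and, for distinct $i,j\ge2$,
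$$M^0_{1j}:=L_1(p_j),\qquad M^0_{i1}:=-L_i(p_1),\qquad M^0_{ij}:=\frac{L_i(p_j)}{\alpha_i-\alpha_j}\,.$$
We call the comb {\em general} if $Q_1(w)\ne0$, if $L_i(p_1)Q_i(w_i)f(w_i)\ne0$ for $i\ge2$, if the $\alpha_i$ are distinct, and if $\det M^0\ne0$.
\end{ttt}

\begin{lem}\label{det}
The general combs form a dense open set.
\end{lem}

\begin{proof}
Work over $\overline k$. By irreducibility, each condition may be checked separately. The pairs $(p_1,w)$ and $(p_i,w_i)$ can each be made a general point of $X$ together with a general tangent vector. Further, $\alpha_i$ is a non-constant function of $p_i$. This leaves the determinant.

\step{First step.} The cases $n=2,3$.

For $n=2$, the determinant is $L_1(p_2)L_2(p_1)$. For $n=3$, it is
$$\frac{L_1(p_3)L_3(p_2)L_2(p_1)-L_1(p_2)L_2(p_3)L_3(p_1)}{\alpha_2-\alpha_3}\,.$$
Choose $p_2\tg p_3$ with $p_2\ne p_3$. Then $L_2(p_3)=0$ and $L_3(p_2)\ne0$. So the numerator is non-zero for general $p_1$.

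\step{Second step.} From $n$ to $n+2$.

Fix a sufficiently general comb with $n$ points and a general scalar $\alpha$. Put $u:=\alpha p_1+w$ and $\Pi:=\{p\in X\mid L_p(u)=0\}$. Then $u$ is a general point of $\bP(V)$, and $p_1$ is a general point of $\Pi$. The polar quadrics have no base point, so $\Pi$ is smooth and irreducible of degree six. In particular, it lies in no hyperplane section of $X$. Hence, for general $p,p'\in\Pi$, none of
$$L_p(p'),\quad L_{p'}(p),\quad L_p(p_1),\quad L_{p'}(p_1)$$
vanishes. At $(p_{n+1},p_{n+2})=(p,p')$, we have $\alpha_{n+1}=\alpha_{n+2}=\alpha$. The new determinant, multiplied by $(\alpha_{n+1}-\alpha_{n+2})^2$, is regular at this point. Its value is $L_p(p')L_{p'}(p)$ times the old determinant.
\end{proof}

\begin{propo}\label{comb}
Let $K\supseteq k$ be complete for a non-trivial absolute value. Given a general comb over $K$ and neighbourhoods $U_i\subseteq X(K)$ of the $q_i$, there are $a\in K^n$ and $y\in U_n$ such that $(p,a,y)$ is regular and $\Theta(p,a,y)$ is a split configuration lying in $U_1\times\dots\times U_{n-1}$.
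\end{propo}

\begin{proof}
{\em First step.} Smoothing the comb.

For small $\varepsilon\in K$, consider
$$\delta(t):=tp_1+w+\varepsilon\sum_{i=2}^n\frac{p_i}{t-b_i}\,.$$
At $t=\infty$, this curve is tangent to $X$, as $w\in T_{p_1}$. Tangency at $t=b_i$ means
$$L_i\Big(b_ip_1+w+\varepsilon\sum_{j\ne1,i}\frac{p_j}{b_i-b_j}\Big)=0 .$$
For $\varepsilon=0$, a solution is $b_i=\alpha_i$, and the Jacobian matrix is diagonal with entries $L_i(p_1)\neq0$. The implicit function theorem gives solutions $b_i(\varepsilon)$ tending to $\alpha_i$.

\step{Second step.} The residual points.

The function $f(tp_1+w)=tQ_1(w)+f(w)$ has a simple zero, corresponding to $q_1$. It is different from the $\alpha_i$, as $f(w_i)\ne0$. So $f(\delta)$ has a simple zero $t_1\in K$ with $\delta(t_1)\to q_1$ for $\varepsilon\to0$.

For $i\geq2$, substitute $t=b_i+\varepsilon\tau$. At $\varepsilon=0$, the curve becomes $w_i+p_i/\tau$, and $f$ becomes $Q_i(w_i)/\tau+f(w_i)$. This has a simple zero at some $\tau\ne0$, corresponding to $q_i$. So $f(\delta)$ has a simple zero $t_i\in K$, different from $b_i$, with $\delta(t_i)\to q_i$.

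Fix a small $\varepsilon\ne0$. The $n$ tangencies and the distinct zeroes $t_1,\dots,t_n$ account for all $3n$ intersections of $\delta$ with $X$.

\step{Third step.} Regularity.

In the coordinate $1/(t-t_n)$, the curve takes the form of \ref{constr}, with
$$y=\delta(t_n),\qquad a_1=0,\qquad a_i=1/(b_i-t_n).$$
Put $u_1:=1$ and $u_i:=b_i-t_n$. Then $M_{ij}=-u_iu_jM^\varepsilon_{ij}$, where $M^\varepsilon$ arises from $M^0$ by replacing each $\alpha_i$ with $b_i$. For small $\varepsilon$, this shows $\det M\ne0$.
\end{proof}

\begin{rem}
Lowering the degree of a point by residual intersections goes back to Coray \cite{Co}. Alexeev and Schreieder \cite{AS} use tangent directions at a point of degree four, and a twisted cubic having these directions, in their proof of the Cassels--Swinnerton-Dyer conjecture for surfaces. Smoothing trees of rational curves is a technique of Koll\'ar, Miyaoka, and Mori. The purpose of Proposition \ref{comb} is to locate the residual points.
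\end{rem}

\section{From zero-cycles to totally split points}

\begin{ttt}
In this section and the next, $k$ is a number field and $\Sigma\neq\emptyset$. Let $E$ be an \'etale $k_\Sigma$-algebra having the same degree at all $v\in\Sigma$. A point $P\in X(E)$ is {\em global} if it comes from $X(k')$ for some \'etale $k$-algebra $k'$ and some isomorphism $k'\otimes_kk_\Sigma\cong E$. Such algebras $k'$ exist by Krasner's lemma.

Let $C(E)\subseteq X(E)$ be the closure of the set of global points. Here $k'$ is allowed to vary. The configurations in $C(E)$ are called {\em approximable}. Disjoint unions of approximable configurations are approximable, and $C(k_\Sigma)=C$.

We will use the following consequence of weak approximation in vector spaces. In a vector bundle over a $k$-variety, a $k_\Sigma$-point is a limit of $k$-points as soon as its image in the base is.
\end{ttt}

\begin{lem}\label{open}
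{\rm a)} The set $C(E)$ is open in $X(E)$.

\noindent{\rm b)} A line over $E$ meeting $X$ transversally cuts out an approximable configuration.

\noindent{\rm c)} If $p\in C$ and $p\tg q$, then $q\in C$.
\end{lem}

\begin{proof}
a) Let $P$ be the limit of global points $P_j\in X(k_j)$. Choose $\xi\in\bA^N(E)$ as in \ref{sweep}, for each factor of $E$. For $\xi'$ near $\xi$, the values of \eqref{eqsweep} fill a neighbourhood of $P$. Choose $\xi_j,\xi'_j\in\bA^N(k_j)$ tending to $\xi,\xi'$. The global points $\psi(\xi_j')\circ(\psi(\xi_j)\circ P_j)$ tend to the value at $\xi'$.

b) Approximate the line by one over $k'$ and apply Krasner's lemma.

c) Approximate $p$ and the tangent line by rational ones.
\end{proof}

\begin{propo}\label{stable}
Let $y\in X(k_\Sigma)$. Suppose there is a zero-cycle $z$ on $X$ such that $y_v\sim z$ on $X_{k_v}$ for all $v\in\Sigma$. Then there is an approximable configuration $B$ such that $y\sqcup B$ is approximable.
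\end{propo}

\begin{proof}
Let $\calG\subseteq\bigoplus_{v\in\Sigma}\calZ_{k_v}$ be the group of differences of approximable configurations. It suffices to show $y\in\calG$. Indeed, an equality $y=B'-B$ in this free abelian group means $B'\cong y\sqcup B$. Regarding $z$ as an element of $\calZ_k$, we clearly have $z\in\calG$.

\step{First step.} We may assume that the data are algebraic.

A transversal line through $y$ cuts out a configuration $y\sqcup y^*$. By Lemma \ref{open}, this is approximable, and so is $y'\sqcup y^*$ for every $y'$ near $y$. Hence $y'-y\in\calG$.

The point $y_v$ and the rational equivalence $y_v\sim z$ spread out over a smooth finitely generated $k$-subalgebra of $k_v$. The inclusion is a $k_v$-point of its spectrum, and the points with algebraic coordinates are dense among the $k_v$-points. Specializing to one nearby, we may assume that $y_v$ and the equivalence are defined over a number field $k_1\subset k_v$, depending on $v$.

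\step{Second step.} Moving in a pencil at one place only.

Fix $v$. By Lemma \ref{pencil}, $y_v-z$ is the boundary of a pencil $\varphi$ over $k_1$. Let $w_0$ be the place of $k_1$ given by the inclusion into $k_v$. Its completion is $k_v$.

The \'etale fibres $\varphi^{-1}(t)$ for $t\in\bP^1(k_1)$, viewed as $k$-schemes, are global configurations. Let $t$ tend to $0$ at $w_0$ and to $\infty$ at all other places of $k_1$ above $\Sigma$. As $\varphi$ is \'etale over $0$ and $\infty$, the fibres converge to an approximable configuration. Subtract the global configuration $\varphi^{-1}(\infty)$. The result is an element of $\calG$ with component $y_v-z$ at $v$ and $0$ elsewhere. Summation over $v$ yields $y-z\in\calG$.
\end{proof}

\begin{propo}\label{split}
Under the same assumptions, there are $m\ge0$ and $d_1,\dots,d_m\in C$ such that $(y,d_1,\dots,d_m)\in C(k_\Sigma^{m+1})$.
\end{propo}

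\begin{proof}
{\em First step.} Local curves.

Take $B\in C(E)$ as in Proposition \ref{stable}, and $x_0\in X(k)$ different from all the $y_v$. By Lemma \ref{open}.a), we may move $B$ slightly. So assume that each $B_v$ is a closed subscheme of $X_{k_v}$ missing $y_v$ and $x_0$.

Fix a large integer $e\ge2\deg B+1$. By Bertini's theorem \cite{AK}, there is, for each $v$, a smooth curve $\Gamma_v\subset X_{k_v}$ that is cut out by $r-1$ forms of degree $e$ and contains $y_v$, $x_0$, and $B_v$. These curves are geometrically connected, of the same genus $g$. The group $J:=\prod_v\operatorname{Jac}(\Gamma_v)(k_v)$ is compact.

\step{Second step.} Split divisors near $x_0$.

Choose an open neighbourhood $U=\prod U_v\subseteq C$ of $x_0$ in $\prod\Gamma_v(k_v)$, with $y_v\notin U_v$. Let $O_m\subseteq J$ consist of the classes of $d_1+\dots+d_m-mx_0$, where the $d_i\in U$ are pairwise distinct at every $v$.

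Suppose $m,m'>2g$. Then $O_m$ is open and non-empty, as the Abel--Jacobi map is submersive at such tuples. A small move of $d_1+\dots+d_m$ in its linear system keeps the points rational and in $U$, and lets them avoid any given finite set. Hence $O_m+O_{m'}\subseteq O_{m+m'}$.

Take $o\in O_m$. By compactness, there is $j\ge2$ for which $jo$ is so close to $0$ that $o-jo\in O_m$. Then $0=(j-1)o+(o-jo)\in O_{jm}$. We may thus fix $m>2g$ such that $O_m$ is a neighbourhood of $0$.

Move $B$ slightly along the curves, to a subscheme $B'$ disjoint from $B$, $y$, and $x_0$. Then $B'\in C(E)$, and the class of $B-B'$ lies in $O_m$. So, on each $\Gamma_v$,
\begin{equation}\label{lineq}
y+d_1+\dots+d_m\sim(y+B)-B'+mx_0
\end{equation}
for suitable distinct points $d_i\in U$.

\step{Third step.} Globalization.

Consider the variety of pairs $(Z,Z')$ of disjoint reduced finite subschemes of $X\setminus\{x_0\}$, of degrees $1+\deg B$ and $\deg B$. Its $k_\Sigma$-point $(y\sqcup B,B')$ is a limit of $k$-points.

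Over this variety, the $(r-1)$-tuples of forms of degree $e$ vanishing on $Z\cup Z'\cup\{x_0\}$ form a vector bundle, by the choice of $e$. Over the open part where they cut out a smooth curve $\Gamma\subset X$, the spaces $H^0(\Gamma,\calO(Z-Z'+mx_0))$ form a vector bundle, as $m+1>2g-2$.

Relation \eqref{lineq} provides a $k_\Sigma$-point of the last total space. It is a limit of $k$-points. The zero schemes of the corresponding sections are global configurations. By the implicit function theorem, they are eventually split over $k_\Sigma$ and tend to $(y,d_1,\dots,d_m)$.
\end{proof}

\begin{rem}
The use of the compactness of local Jacobians to produce totally split divisors is taken from Moret-Bailly \cite{MB}. The additional feature here is that exactly one of the points lies at $y$.
\end{rem}

\section{Weak approximation}

\begin{ttt}
For $n\ge1$, put
$$P_n:=\{p_1\in X(k_\Sigma)\mid(p_1,\dots,p_n)\in C(k_\Sigma^n)\text{ for some }p_2,\dots,p_n\in C\}.$$
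These sets are open by Lemma \ref{open}.a). We have $P_1=C$ and, by adjoining a rational point, $P_n\subseteq P_{n+1}$.
\end{ttt}

\begin{lem}\label{down}
Let $n\ge2$. If $p\in\overline{P_n}$ and $p\tg q$, then $q\in\overline{P_{n-1}}$.
\end{lem}

\begin{proof}
Let $U$ be an open neighbourhood of $q$. Every point near $p$ has a tangent line with residual point in $U$. The sets $C$ and $C(k_\Sigma^n)$ are open. By Lemma \ref{det}, we therefore find a comb over $k_\Sigma$, general at every place, such that
$$(p_1,\dots,p_n)\in C(k_\Sigma^n),\qquad p_2,\dots,p_n\in C,\qquad q_1\in U .$$
Lemma \ref{open}.c) shows $q_2,\dots,q_n\in C$. Apply Proposition \ref{comb} at each place. We obtain $a\in k_\Sigma^n$ and $y\in C$ such that $((p_i),a,y)$ is regular and $\Theta((p_i),a,y)\in U\times C^{n-2}$.

Now approximate $(p_i)$ by a global point $P\in X(k')$, then $a$ by an element $a'\in k'$, and $y$ by a point $y'\in X(k)$. For close approximations, $(P,a',y')$ is regular. The configurations $\Theta(P,a',y')$ are global. They are split over $k_\Sigma$ and tend to $\Theta((p_i),a,y)$, since simple roots of $R$ persist and vary continuously. Hence $U$ meets $P_{n-1}$.
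\end{proof}

\noindent{\bf Proof of Theorem \ref{A}.}
a) Openness is Lemma \ref{open}.a). Chow classes are locally constant by \ref{sweep}, so $Y$ is closed. It contains $X(k)$.

b) Let $Y_0$ be the set of points satisfying the assumption of Proposition \ref{stable}. It is closed by \ref{sweep}, hence compact. By Proposition \ref{split}, it is covered by the increasing sequence of open sets $P_n$. So $Y_0\subseteq P_m$ for some $m$.

Let $y_0\in Y$, with global class $z$. Then $\deg z\equiv1\pmod3$. Adding a multiple of three times a rational point, we may assume $\deg z=1$. Then $y_{0,v}-z\in3A_0(X_{k_v})$. By Fact \ref{six},
$$y_{1,v}\sim H-2y_{0,v}\sim H-2z .$$
Thus $y_1\in Y_0\subseteq P_m$. Applying Lemma \ref{down} repeatedly, we find $y_m\in\overline{P_1}=C$.

c) Use the constant chain. \qed

\begin{coro}\label{surf}
Let $S$ be a smooth cubic surface over a number field $k$ with $S(k)\ne\emptyset$, and let $y\in S(k_\Sigma)$ be an inflection point.

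\noindent{\rm a)} The point $y$ is a limit of rational points if and only if there is a zero-cycle $z$ of degree one on $S$ such that $\beta(z)=\beta(y_v)$ for all finite $v\in\Sigma$ and all $\beta\in\Br(S_{k_v})$ of $3$-power order.

\noindent{\rm b)} This is automatic if $H^1(k_v,\Pic\overline S)$ has order prime to $3$ at each finite place $v\in\Sigma$ of bad reduction.

\noindent{\rm c)} Assume that the complex
$$A_0(S)\longrightarrow\bigoplus_vA_0(S_{k_v})\longrightarrow\Hom(\Br(S),\mathbb Q/\mathbb Z)$$
is exact, as conjectured in \cite{CS2}. Then $y$ is a limit of rational points whenever it extends to a point of the Brauer--Manin set. If, in addition, the Galois group of the lines contains the simple group of order $25\,920$, then every inflection point is such a limit.
\end{coro}

\begin{proof}
At an infinite place, $A_0(S_{k_v})$ is annihilated by $2$. At a finite place, \cite{CT} and Tate duality show that the Brauer pairing embeds $A_0(S_{k_v})$ into the dual of $H^1(k_v,\Pic\overline S)$. Moreover, $A_0(S_{k_v})=0$ in the case of good reduction \cite{CT}. In view of Fact \ref{six}, a) and b) follow from Theorem \ref{A}.c).

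For c), apply exactness to the classes $y_v-x_0$, where $x_0\in S(k)$. By \cite{SD1}, $\Br(S)\ne\Br(k)$ requires a Galois invariant double-six or a Galois invariant triple of Steiner trihedral pairs. The simple group stabilizes neither.
\end{proof}

\begin{rem}
The assumption in b) holds when each of the decomposition groups in question stabilizes a double-six. Indeed, a Sylow $3$-subgroup then stabilizes six skew lines, so that $\Pic\overline S$ is a permutation module for it.

This applies, for every $\Sigma$, to an integral cubic form whose normalized discriminant is squarefree. At a bad place, the reduction then has a single non-degenerate double point \cite{PS}. The decomposition group preserves the vanishing cycle up to sign, and hence the corresponding double-six.
\end{rem}

\section{Universal torsors}

\begin{ttt}
Let $S$ be a smooth cubic surface over a field $K$ of characteristic zero, $T$ the torus with character group $\Pic\overline S$, and $\calT\to S$ a universal torsor with $\calT(K)\ne\emptyset$. Taking fibres and corestrictions defines a homomorphism $\tau\colon\CH_0(S)\to H^1(K,T)$.

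We need the following result. Both parts follow from the exact sequences of Bloch \cite{Bl}, see also \cite{CS2}, and the vanishing of $H^1(K,K_2\overline K(S)/K_2\overline K)$ in the presence of a rational point, due to Colliot-Th\'el\`ene \cite{CT}.
\end{ttt}

\begin{fac}\label{bloch}
{\rm a)} The map $\tau$ is injective on $A_0(S)$.

\noindent{\rm b)} Let $h\in T(K)\subseteq\Hom(\Pic\overline S,\overline K{}^*)$. Then there are integral curves $\Gamma_i\subset S$ and functions $\varphi_i\in K(\Gamma_i)^*$ with $\sum\dv\varphi_i=0$ such that $h(D)=\prod_i\varphi_i(D|_{\Gamma_i})$ for every divisor $D$ on $\overline S$ in general position.
\end{fac}

Part b) expresses the surjectivity of $H^1(S,\mathscr K_2)\to(\Pic\overline S\otimes\overline K{}^*)^{\operatorname{Gal}}$, the target being identified with $T(K)$ by the intersection form.

\begin{ttt}
For a smooth geometrically integral $K$-variety $W$, let $R(W)$ be the set of $R$-equivalence classes of $K$-points on a smooth projective model. This is independent of the model, compatible with products, and functorial for rational maps \cite{CS1,KS}. There is a functorial specialization map $R(W_{K((s))})\to R(W)$ \cite{Ko2}. For the torus, $R(T)=T(K)/R$ \cite{CS1}.

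Every class in $R(\calT)$ is represented by a point of $\calT(K)$. To see this, use the model $\calT\times^TT^c$, for $T^c$ a smooth projective equivariant compactification of $T$. A fibre that has a $K$-point is the compactification of a trivial torsor, and the statement for $T$ applies.
\end{ttt}

\begin{ttt}
Let $W_n$ be the smooth variety of pairs consisting of a monic separable polynomial $g$ of degree $n$ and a point of $S(K[t]/(g))$. A configuration $A$ of degree $n$ defines a class $[A]\in R(W_n)$. This does not depend on the choice of a generator of the algebra, as the generators form an open subset of an affine space. Disjoint union is induced by a rational map $W_m\times W_n\dashrightarrow W_{m+n}$. Further, $R(W_1)=R(S)$.

Given a pencil, choose a function on $\Gamma$ that restricts to prescribed generators on the fibres over $0$ and $\infty$. This yields a rational map $\bP^1\dashrightarrow W_n$ and shows $[\varphi^{-1}(0)]=[\varphi^{-1}(\infty)]$. Finally, \ref{constr} defines a rational map
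$$\Theta\colon W_n\times S\dashrightarrow W_{n-1}.$$
\end{ttt}

\begin{propo}\label{three}
Suppose that the absolute Galois group of $K$ is a pro-$3$-group. Then $R(\calT)$ consists of one element.
\end{propo}

\begin{proof}
Let $p\in S(K)$ lie on none of the 27 lines. As $K$ has no quadratic extension, $Q_p$ has a rational zero on $\bP(T_p/p)$. So $p$ is an inflection point. The residual points of the tangent lines at $p$ define a morphism $\bP^1\to S$ that takes the value $p$ at this zero. Hence $p\tg q$ implies that $p$ and $q$ are $R$-equivalent. Choosing $p$ in the image of $\calT(K)$, which is possible by \ref{sweep}, we also see $\tau(H)=3\tau(p)=0$.

\step{First step.} For all $p_1,\dots,p_n\in S(K)$,
\begin{equation}\label{cancel}
\Theta_*\big([p_1,\dots,p_n],[p_n]\big)=[p_1,\dots,p_{n-1}] .
\end{equation}

Both sides depend only on the $R$-equivalence classes of the $p_i$. These are Zariski dense. So we may assume that the $p_i$ lie on no line and belong to a general comb over $K$. Apply Proposition \ref{comb} over $K((s))$, taking for $U_i$ the set of points that reduce to $q_i$. Specialization yields $\Theta_*([p_1,\dots,p_n],[q_n])=[q_1,\dots,q_{n-1}]$. Each $q_i$ is $R$-equivalent to $p_i$.

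\step{Second step.} The group $T(K)$ acts transitively on $R(\calT)$.

Let $x\neq x'$ lie in the image of $\calT(K)$. By Fact \ref{bloch}.a), $x\sim x'$. Lemma \ref{pencil} gives a pencil with fibres $x\sqcup A$ and $x'\sqcup A$, for some $A\in S(E)$. So $[x\sqcup A]=[x'\sqcup A]$.

Enlarge $A$ to the configuration cut out by a transversal $E$-line through it. The lines over $E$ are parametrized by a rational $K$-variety. The class of $A$ is therefore unchanged if this line is replaced by a $K$-line through three distinct points of $S(K)$. A constant pencil then replaces $A$ by a split configuration. Thus
$$[x,z_2,\dots,z_n]=[x',z_2,\dots,z_n]$$
for certain $z_i\in S(K)$. Repeated use of \eqref{cancel} shows that $x$ and $x'$ are $R$-equivalent.

A $T$-torsor on $\bA^1$ is constant. Hence a chain of rational curves from $x$ to $x'$ lifts to $\calT$, starting at any given point above $x$. Transitivity follows.

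\step{Third step.} Lifting $\Theta$ to torsors.

Let $\calT_n\to W_n$ be the $T$-torsor whose fibre at $P\in S(E)$ is the corestriction of $P^*\calT$. It is obtained by descent from the product of the $n$ pull-backs of $\calT$ to $S^n$. Apply $\tau$ to \eqref{class}, over the function field of $W_n\times S$. Since $\tau(H)=0$, the torsor $\Theta^*\calT_{n-1}$ is generically isomorphic to $\calT_n^{-2}\otimes\calT^{-1}$. We obtain a rational map
$$\widetilde\Theta\colon\calT_n\times\calT\dashrightarrow\calT_{n-1}\qquad\text{with}\qquad\widetilde\Theta(h\xi,\eta)=h^{-2}\,\widetilde\Theta(\xi,\eta)\quad(h\in T).$$
Consequently, if $h\in T(K)$ fixes an element of $R(\calT_n)$, then $h^{-2}$ fixes one of $R(\calT_{n-1})$.

\step{Fourth step.} Every $h\in T(K)$ fixes an element of some $R(\calT_n)$.

Take curves and functions as in Fact \ref{bloch}.b). Normalize the curves, factor the functions according to Lemma \ref{pencil}.b), and use one copy of the curve for each factor. Add a constant pencil according to Lemma \ref{pencil}.a). The result is a pencil $\varphi\colon\Gamma\to\bP^1$ whose fibres over $0$ and $\infty$ are isomorphic to the same configuration $A$. It satisfies
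$$h(D)=\varphi(D|_\Gamma)$$
for $D$ in general position, as such a divisor misses the constant components. Adding further constant components $\bP^1_{E}$, we may assume that $A$ is a sum of line sections. Then $\tau(A)=0$, so there is a $K$-point $\xi$ in the fibre of $\calT_n$ at $A$.

The pencil gives a rational map $\bP^1\dashrightarrow W_n$ sending both $0$ and $\infty$ to $A$. The pull-back of $\calT_n$ extends to the norm of $\calT|_\Gamma$ along $\varphi$, a torsor on $\bP^1$. Let $\sigma$ be its section over $\bP^1\setminus\{1\}$ with $\sigma(0)=\xi$. Write $\sigma(\infty)=h'\xi$. Then $h'$ fixes the class of $\xi$.

To compute $h'$, let $D$ be in general position, $\varphi_*(D|_\Gamma)=\sum n_j[t_j]$, and $\sigma_D$ the image of $\sigma$ under the character $D$. Divide the norm of the canonical rational section of $\calO(D)$ by $\sigma_D$. The quotient is a function on $\bP^1$ of the form
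$$c\prod_j\Big(\frac{t-t_j}{t-1}\Big)^{n_j}.$$
The norm takes the same value in the two identified fibres. Comparing $t=0$ with $t=\infty$, we find $h'(D)=\prod t_j^{n_j}=h(D)$. Thus $h'=h$, or $h^{-1}$ under the opposite sign convention for torsors. Either proves the claim.

\step{Fifth step.} Conclusion.

Let $h\in T(K)$. As $\calT_1=\calT\times\bA^1$, the last two steps show that $h^{(-2)^{n-1}}$ fixes an element of $R(\calT)$. Since the action is transitive and $T(K)$ is commutative, it fixes every element.

The action factors through $T(K)/R$. Norms from a splitting field of $T$ are $R$-trivial, so this group is annihilated by a power of $3$. Hence $h$ itself acts trivially. An action that is both trivial and transitive has a single point.
\end{proof}

\noindent{\bf Proof of Theorem \ref{B}.}
The degree map is surjective, as there is a rational point. Since $\calT^c$ is geometrically rational, $A_0(\calT^c_K)$ is a torsion group. Fix a prime $\ell$. The $\ell$-primary part injects into the corresponding group over the fixed field of a Sylow pro-$\ell$-subgroup of the absolute Galois group. So we may assume that the absolute Galois group of $K$ is a pro-$\ell$-group.

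\step{First case.} $\ell\ne3$.

One of the 27 lines is then defined over $K$. Contracting it yields a quartic del Pezzo surface $S'$, and $\calT_K$ is birational to $\calT'\times\mathbf G_m$ for a universal torsor $\calT'\to S'$ with a $K$-point. By the theorem of Tschinkel and Zhang \cite{TZ}, such a torsor is $K$-rational. Hence $A_0(\calT^c_K)=0$.

\step{Second case.} $\ell=3$.

Fix $\xi_0\in\calT(K)$ and let $\xi$ be a closed point of $\calT^c_K$. Proposition \ref{three} applies over the residue field of $\xi$. There, $\xi$ is $R$-equivalent to $\xi_0$. Pushing forward, we obtain $\xi\sim\deg(\xi)\,\xi_0$. \qed

\end{document}
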